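\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}

\begin{document}

\title[Asymptotically maximal Seshadri constants]
{Asymptotically maximal Seshadri constants at very general points}
\author{Claude}
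\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Steffens's estimate for Seshadri constants on surfaces of
Picard number one extends asymptotically to hyperk\"ahler manifolds,
Calabi--Yau manifolds, abelian varieties and smooth hypersurfaces of any
dimension. For arbitrary varieties of Picard number one, we show that
this extension is false in every composite dimension.
\end{abstract}

\maketitle

\section*{Introduction}

The local positivity of an ample line bundle $L$ at a point $x$ of a
smooth projective $n$-fold $X$ is measured by the Seshadri constant
$\ep(L;x)$, the infimum of $L\cdot\Gamma/\mult_x\Gamma$ over the curves
$\Gamma$ through $x$. Its value $\ep(L)$ at a very general point is at
most $(L^n)^{1/n}$. Steffens \cite{St} proved that this bound is almost
attained on every surface of Picard number one: the ample generator
satisfies $\ep(L)\ge\lfloor\sqrt{L^2}\rfloor$. The literal analogue
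fails for $n\ge4$, because the theta divisor of a hyperelliptic Jacobian
has $L^n=n!$ and $\ep(L)<2$ \cite{La1}. This example has bounded degree
in each dimension, and it leaves the following question.

\begin{quest}\label{question}
Fix $n\ge2$. Let $X$ range over the smooth projective $n$-folds of
Picard number one, and let $L$ be the ample generator of $\NS(X)$ modulo
torsion. Does $\ep(L)/(L^n)^{1/n}$ tend to $1$ as $L^n\to\infty$?
\end{quest}

On a surface, a curve that forces $\ep(L)$ to be small is a divisor, so
its degree is a multiple of $L^2$. In higher dimension the hypothesis on
the Picard number gives no such control on curves.

Ein, K\"uchle and Lazarsfeld \cite{EKL} proved that $\ep(L)\ge1/n$ in
general, and Hwang and Keum \cite{HK} showed that a sufficiently small
ratio $\ep(L)/(L^n)^{1/n}$ comes from a rational fibration. On a simple
abelian variety the ratio is at least $1/n$ \cite{Na1}, and on a very
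general one it exceeds $1/4$ \cite{La1,Ba}. Sharper results have been
obtained by specialization for very general members of certain families,
such as hypersurfaces \cite{It} and cyclic covers of the plane
\cite{Ro}. The theorem below needs no generality in moduli beyond the
condition on the Picard number.

\begin{thm}\label{main-intro}
For every $n\ge2$ there is a constant $\kappa>0$ with the following
property. Let $X$ be a hyperk\"ahler manifold, a Calabi--Yau manifold or
an abelian variety, of dimension $n$ and Picard number one. If the ample
generator $L$ has degree $d=L^n$, then
$$
\ep(L)\ge(1-3n\,d^{-\kappa})\,d^{1/n}.
$$
In the first two cases one can take $\kappa=1/n^2$.
\end{thm}

We also observe that every smooth hypersurface of degree $d$ in
$\PP^{n+1}$ satisfies $\ep(\cO(1))\ge d^{1/n}-2n$
(Proposition~\ref{hypersurface}). Some restriction on $X$ is however
necessary.

\begin{thm}\label{negative-intro}
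Question~\ref{question} has a negative answer whenever $n$ is composite.
\end{thm}

We do not decide Question~\ref{question} for arbitrary varieties of odd
prime dimension.

The proof of Theorem~\ref{main-intro} starts with the differentiation of
divisors with a moving singular point, as in \cite{EL,EKL,Na2}. If
$\ep(L)$ is not close to $d^{1/n}$, then the tangent cones of such
divisors are themselves very singular. We regard these cones as
symmetric differentials, differentiate them again in all tangent
directions, and extract from their singular loci a divisor class on $X$
of small degree. Holonomy prevents this class from vanishing. On an
abelian variety, a divisor of small degree is obtained instead from
polar loci. Both constructions work for any Picard number (see
Theorem~\ref{main}).

Several ingredients have precedents. Semistability of the tangent bundle
was used to control jets by Ran and Clemens \cite{RC}. Bounding the
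height of a component common to two consecutive multiplicity loci is the
method of Faltings's product theorem \cite{Fa}. A positivity statement
close to Lemma~\ref{chow}, for bundles on curves, appears in \cite{HP}.
We also mention the recent result that Seshadri constants at $r$ very
general points are maximal for $r\ge r_0(X,L)$ \cite{OAI}, which does
not address the case of one point.

The ground field is $\C$, and the meaning of ``very general'' is fixed
in Definition~\ref{defi}. By a Calabi--Yau (resp.\ hyperk\"ahler)
manifold we mean a simply connected projective manifold whose Ricci-flat
K\"ahler metrics have holonomy $\mathrm{SU}(n)$ (resp.\
$\mathrm{Sp}(n/2)$).

\section{Geometry of the projectivized tangent bundle}\label{geometry}

This section contains the two constructions of cycles of small degree on
which the main theorem rests.

Let $X$ be a smooth projective variety of dimension $n\ge2$, and let $L$
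be an ample line bundle on $X$. For a subvariety $V$ of dimension $k$
and a nonzero torsion-free sheaf $\cG$, we put
$$
\deg V=L^k\cdot V,\qquad
\mu(\cG)=\frac{c_1(\cG)\cdot L^{n-1}}{\rk\cG\cdot L^n}.
$$
Thus $\mu(L)=1$. Semistability on $X$ refers to this slope. Let
$\pi:P\to X$ be the bundle of lines in $T_X$, and let $\xi$ be the class
of $\cO_P(1)$, so that $\pi_*\cO_P(j)=S^j\Omega_X$.

We will use the following standard form of B\'ezout's inequality.

\begin{lem}\label{bezout}
Let $M$ and $H$ be nef divisors on a smooth projective $n$-fold $Z$, and
let $\Lambda\subset|M|$ be a nonempty linear system. Let $W$ be a union
of irreducible components of the base locus of $\Lambda$, all of
codimension $c$. If every member of $\Lambda$ has multiplicity at least
$\alpha$ along $W$, then
$$
\alpha^c\,(H^{n-c}\cdot W)\le M^c\cdot H^{n-c}.
$$
\end{lem}

\begin{proof}
Put $Z_0=Z$. For $i<c$, define the cycle $Z_{i+1}$ by discarding the
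components of $Z_i$ that lie in the base locus and intersecting the rest
with a general member of $\Lambda$. A discarded component has
codimension $i<c$, so it contains no component of $W$. Hence $Z_i$ has
multiplicity at least $\alpha^i$ along $W$ \cite[Corollary~12.4]{Fu}. By
nefness, the numbers $M^{c-i}\cdot H^{n-c}\cdot Z_i$ do not increase
with $i$. Comparing $i=0$ with $i=c$ gives the claim.
\end{proof}

Suppose that $X$ is hyperk\"ahler or Calabi--Yau, and give it the
Ricci-flat metric in the class $c_1(L)$. Then $T_X$, $\Omega_X$ and
their symmetric powers are Hermite--Einstein, hence semistable, of slope
$0$. By Bochner's principle every holomorphic tensor field on $X$ is
parallel \cite{Be}. Moreover, the holonomy group acts transitively on
each fiber $P_x$.

Let $W\subsetneq P$ be a subvariety dominating $X$, and let $e$ be the
dimension of its general fiber $W_x$. We attach to $W$ the divisor class
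$$
D_W:=\pi_*(\xi^{e+1}\cdot[W])\in\Pic(X).
$$

\begin{lem}\label{chow}
If $X$ is hyperk\"ahler or Calabi--Yau, then $D_W$ is pseudoeffective
and not numerically trivial.
\end{lem}

\begin{proof}
Let $q:Q\to X$ be the bundle whose fiber over $x$ parametrizes
$(e+1)$-tuples $(H_0,\dots,H_e)$ of hyperplanes in $P_x$, and let
$h_0,\dots,h_e$ be its tautological classes. The incidence variety
$$
I=\{(w,H_0,\dots,H_e)\in W\times_XQ\mid w\in H_0\cap\dots\cap H_e\}
$$
has codimension $e+1$ and class $\prod(\xi+h_i)$ in $W\times_XQ$. Now
$\pi_*(\xi^s\cdot[W])$ vanishes for $s<e$, and equals $\delta[X]$ for
$s=e$, where $\delta>0$ is the degree of $W_x$. Therefore the
push-forward of $I$ to $Q$ is an effective divisor of class
$\delta\sum h_i+q^*D_W$. Its equation is a nonzero section
$$
\Phi\in H^0\bigl(X,(S^\delta T_X)^{\otimes(e+1)}\otimes\cO_X(D_W)\bigr).
$$
For general $x$, the value $\Phi(x)$ is the Chow form of $W_x$, and so
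it determines $W_x$.

We can view $\Phi$ as a nonzero map
$\Omega_X^{\otimes\delta(e+1)}\to\cO_X(D_W)$. By \cite{CP}, when $K_X$
is pseudoeffective, every torsion-free quotient of a tensor power of
$\Omega_X$ has pseudoeffective determinant. Thus $D_W$ is
pseudoeffective.

If $D_W\equiv0$, then $\cO_X(D_W)$ is trivial, since $X$ is simply
connected. Then $\Phi$ is parallel, and $W_x$ is a nonempty proper
subset of $P_x$ invariant under holonomy. This contradicts transitivity.
\end{proof}

The next lemma produces subvarieties $W$ for which $D_W$ is small. Given
a subsheaf $\cG\subset S^j\Omega_X$, we write $\cG(x)$ for its image in
the fiber at $x$. This is a space of forms of degree $j$ on $P_x$.

\begin{lem}\label{height}
Let $X$ be hyperk\"ahler or Calabi--Yau, and fix $j\ge1$, $\beta>0$ and
$0<\sigma\le1$. Let $\cG\subset S^j\Omega_X$ be a nonzero subsheaf with
$\mu(\cG)\ge-\beta j$. Assume that, for $x$ in a Zariski dense subset of
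$X$, there is a point of $P_x$ at which all forms in $\cG(x)$ have
multiplicity at least $\sigma j$. Then there is a subvariety
$W\subsetneq P$ dominating $X$ such that
$$
\mu(\cO_X(D_W))\le n\beta\,(n/\sigma)^{n-1}.
$$
\end{lem}

\begin{proof}
Replacing $\cG$ by its maximal destabilizing subsheaf, we may assume
that it is semistable. Let $U\subset X$ be a dense open set over which
$\cG$ is a subbundle. For an integer $0\le a<\sigma j$, let
$B_a\subset\pi^{-1}(U)$ be the set of pairs $(x,p)$ such that all forms
in $\cG(x)$ have multiplicity greater than $a$ at $p$. By Euler's
formula, $B_a$ is the zero locus of the map
\begin{equation}\label{derivatives}
\pi^*(\cG\otimes S^aT_X)\to\cO_P(j-a)
\end{equation}
given by partial derivatives of order $a$. These proper closed subsets
decrease with $a$, and by assumption they all dominate $X$.

Put $b=\lfloor\sigma j/n\rfloor$. Choose irreducible components $W_i$ of
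$B_{ib}$, dominating $X$, with
$$
W_{n-1}\subset\dots\subset W_1\subset W_0.
$$
Their codimensions lie between $1$ and $n-1$, so $W_i=W_{i+1}$ for some
$i$. Let $W$ be the closure of $W_i$ in $P$, let $c$ be its codimension,
and put $a=ib$. After shrinking $U$, we may assume that for $x\in U$ the
fiber $W_x$ is reduced, has pure codimension $c$, and has no component
lying in another component of $B_a$.

Since $W_i\subset B_{a+b}$, the derivatives of order $a$ of the forms in
$\cG(x)$ have multiplicity at least $b+1$ along $W_x$ for every
$x\in U$. At a general point of each component of $W_x$ the map
$W\to X$ is smooth. Near such a point, the image of \eqref{derivatives}
is therefore contained in $I_W^{b+1}\otimes\cO_P(j-a)$.

Let $C\subset X$ be a general complete intersection curve of members of
high multiples of $|L|$, let $g$ be its genus, and put $\ell=L\cdot C$.
By the restriction theorem of Mehta and Ramanathan \cite{MR}, the
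bundles $\cG|_C$ and $T_X|_C$ are semistable. Hence
$\cH=(\cG\otimes S^aT_X)|_C$ is semistable, and its slope on $C$ is at
least $-\beta j\ell$. On the $n$-fold $P_C=\pi^{-1}(C)$, with fiber $F$,
the class $\xi$ is nef, and
$$
\xi^n=0,\qquad\xi^{n-1}\cdot F=1.
$$
The map $W\to X$ is flat outside a subset of codimension at least two in
$X$, which $C$ avoids. So $W_C=W\cap P_C$ is generically reduced, all
its components dominate $C$, and $\xi^{n-c}\cdot W_C=D_W\cdot C$.

For $N\ge1$, put $q_N=\lceil N\beta j\ell\rceil+2g$. The twist of
$S^N\cH$ by a line bundle of degree $q_N$ is semistable of slope at
least $2g$, hence globally generated. Through the $N$-th power of
\eqref{derivatives}, its sections define a linear system on $P_C$ of nef
class $N(j-a)\xi+q_NF$. Over $C\cap U$ the base locus of this system is
$B_a\cap P_C$. Thus the components of $W_C$ are components of the base
locus, and every member has multiplicity at least $N(b+1)$ along them.
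Lemma~\ref{bezout}, with $H=\xi$, gives
$$
\bigl(N(b+1)\bigr)^c\,(D_W\cdot C)\le c\,(Nj)^{c-1}q_N.
$$
We divide by $N^c\ell$ and let $N\to\infty$. As $b+1>\sigma j/n$, we
obtain $\mu(\cO_X(D_W))\le c\beta(n/\sigma)^c$, and $c\le n-1$.
\end{proof}

Lemma~\ref{chow} has no analogue when the holonomy is trivial. For
abelian varieties we use the tangent bundles of subvarieties instead.

\begin{lem}\label{polar}
Let $X$ be a simple abelian variety, and put $\ep=\ep(L;0)$. Every
subvariety $V\subset X$ of dimension $k$, with $2\le k<n$, contains a
subvariety $V'$ of dimension $k-1$ such that
$$
\deg V'\le(k+1)\,(2/\ep)^{k+1}(\deg V)^2.
$$
\end{lem}

\begin{proof}
Let $Z$ be the blow-up of $V\times V$ along the diagonal, with
exceptional divisor $E$. The difference map lifts to a morphism from $Z$
to the blow-up of $X$ at $0$. Denote by $L_1$, $L_2$, $L_+$ and $L_-$
the pull-backs of $L$ to $Z$ by the two projections, the sum and the
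difference. These classes are nef, and $L_++L_-\equiv2(L_1+L_2)$. The
class $M=L_--\ep E$ is also nef. Its restriction to $E$ is $\ep\zeta$,
where $\zeta$ is the pull-back of the hyperplane class of the space
$\PP^{n-1}$ of lines in $T_0X$.

Let $E_0$ be the component of $E$ that contains the bundle of lines in
the tangent bundle of the smooth locus of $V$. We have
\begin{align*}
\ep^{k+1}\,E_0\cdot\zeta^k\cdot L_1^{k-1}
&\le\ep E\cdot M^k\cdot L_1^{k-1}
\le L_-\cdot M^k\cdot L_1^{k-1}
\le L_-^{k+1}\cdot L_1^{k-1}\\
&\le2^{k+1}(L_1+L_2)^{k+1}\cdot L_1^{k-1}
=(k+1)\,2^{k+1}(\deg V)^2.
\end{align*}
Since $\zeta$ is base point free, $E_0\cdot\zeta^k$ pushes forward to an
effective $(k-1)$-cycle on $V$. The inequality bounds its degree, so it
suffices to show that this degree is positive.

As $X$ is simple, $V$ is not a translate of an abelian subvariety. Hence
the tangent spaces $T_yV\subset T_0X$ are not constant, and they still
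vary when $y$ moves on a general complete intersection curve in $V$.
Their projectivizations along this curve then sweep out a variety of
dimension $k$ in $\PP^{n-1}$. This shows that
$E_0\cdot\zeta^k\cdot L_1^{k-1}>0$.
\end{proof}

\section{Seshadri constants at very general points}\label{seshadri}

We keep the notation $X$, $L$ and $n$, and write $v=(L^n)^{1/n}$. Some
points have to be excluded from our estimates: a smooth hypersurface of
any degree may contain a line, along which the Seshadri constant is $1$.
The following convention is well suited to differentiation.

\begin{defi}\label{defi}
Fix a countable algebraically closed field $K\subset\C$ over which $X$
and $L$ are defined. A point of $X$ is \emph{very general} if it lies on
no proper subvariety defined over $K$.
\end{defi}

\begin{rmk}\label{rmk-general}
The group $\mathrm{Aut}(\C/K)$ permutes the very general points
transitively, so $\ep(L;x)$ has the same value $\ep(L)$ at all of them.
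If a subvariety $V\subset X$ contains one very general point, then such
points are Zariski dense in $V$, because only countably many subvarieties
are defined over $K$.
\end{rmk}

Every $K$-derivation $\partial$ of $\C$ acts on
$H^0(X,mL)=H^0(X_K,mL)\otimes_K\C$ through the second factor. In these
terms, the differentiation lemma of \cite{EKL,Na2} reads as follows.

\begin{lem}\label{diff}
Let $x$ be very general, and let $s\in H^0(X,mL)$ be a nonzero section
with $\ord_xs=j>0$.
\begin{enumerate}
\item[(i)] We have $\ord_x\partial s\ge j-1$ for every $\partial$, with
equality for some $\partial$.
\item[(ii)] If $\Gamma$ is an integral curve through $x$ and
$\rho=L\cdot\Gamma/\mult_x\Gamma$, then $\mult_\Gamma s\ge j-m\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose \'etale coordinates $u_1,\dots,u_n$ and a trivialization of $L$
on an affine open set, all defined over $K$. This open set contains $x$.
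For every regular function $g$ on it, the chain rule gives
$$
(\partial g)(x)=\partial(g(x))-
\sum_l\partial(u_l(x))\,\frac{\partial g}{\partial u_l}(x).
$$
We apply this to $s$ and its partial derivatives in the $u_l$, which
commute with $\partial$. It follows that $\partial s$ vanishes to order
at least $j-1$ at $x$. Its term of degree $j-1$ is
$-\sum\partial(u_l(x))\,\partial f/\partial u_l$, where $f$ is the
leading form of $s$. The numbers $u_l(x)$ are algebraically independent
over $K$, so the values $\partial(u_l(x))$ can be prescribed
arbitrarily. This proves (i).

For (ii), let $a=\mult_\Gamma s$, and choose a very general point
$y\in\Gamma$ with $\ord_ys=a$. By (i), applying $a$ suitable derivations
to $s$ gives a section $s'$ with $s'(y)\ne0$ and $\ord_xs'\ge j-a$.
Restricting $s'$ to $\Gamma$, we find
$mL\cdot\Gamma\ge(j-a)\mult_x\Gamma$.
\end{proof}

The next statement is a variant of the gap argument of \cite{EKL}.

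\begin{prop}\label{small}
Suppose that $\ep(L)=(1-\theta)v$ with $\theta>0$. Then through a very
general point $x$ there passes a subvariety $V$ of dimension $k$, with
$0<k<n$, such that
$$
\deg V\le(n/\theta)^{n-k}\,v^k.
$$
\end{prop}

\begin{proof}
Choose an integral curve $\Gamma$ through $x$ and a number $t$ such that
$\rho:=L\cdot\Gamma/\mult_x\Gamma<t<v$. For $m\gg0$, a count of
dimensions gives a nonzero section $s$ of $mL$ with $\ord_xs\ge tm$. By
Lemma~\ref{diff}, we have $\alpha:=\mult_\Gamma s\ge(t-\rho)m$.

Let $\Lambda_a$ be the linear system spanned by the sections obtained
from $s$ by applying at most $a$ derivations. By Lemma~\ref{diff}(i), a
very general point $y$ is a base point of $\Lambda_a$ exactly when
$\ord_ys>a$. In that case all members of $\Lambda_a$ have multiplicity
at least $\ord_ys-a$ at $y$.

Put $b=\lfloor\alpha/n\rfloor$, and choose irreducible components $V_i$
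of the base loci of the systems $\Lambda_{ib}$ such that
$$
\Gamma\subset V_{n-1}\subset\dots\subset V_0\subsetneq X.
$$
For some $i$ we have $V_i=V_{i+1}=:V$. By Remark~\ref{rmk-general}, all
members of $\Lambda_{ib}$ have multiplicity at least $b+1>\alpha/n$
along $V$. With $k=\dim V$, Lemma~\ref{bezout} gives
$$
\deg V\le\Bigl(\frac{n}{t-\rho}\Bigr)^{n-k}v^n.
$$
The left side is an integer, and $t-\rho$ can be taken arbitrarily close
to $\theta v$. The assertion follows.
\end{proof}

This is already enough for hypersurfaces, on which moving subvarieties
are known to have large degree.

\begin{prop}\label{hypersurface}
Every smooth hypersurface $X\subset\PP^{n+1}$ of degree $d$ satisfies
$\ep(\cO_X(1))\ge d^{1/n}-2n$.
\end{prop}

\begin{proof}
We may assume that $d\ge2n$ and that $\ep(\cO_X(1))=(1-\theta)v$ with
$\theta>0$. By \cite[Theorem~A]{BDELU}, every curve through a very
general point $x$ has gonality at least $d-n$, and so degree at least
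$d-n$. Let $V$ be as in Proposition~\ref{small}. Cutting it by general
hyperplanes through $x$, we get
$$
d/2\le d-n\le\deg V\le d\,\bigl(n/(\theta v)\bigr)^{n-k}.
$$
Therefore $\theta v\le2n$.
\end{proof}

In general, subvarieties as in Proposition~\ref{small} do occur in
Picard number one, with $\theta$ bounded away from zero and $L^n$
arbitrarily large. The following examples prove
Theorem~\ref{negative-intro}. They are analogues in higher dimension of
the surfaces isogenous to a product of mixed type \cite{Ca}.

\begin{prop}\label{example}
Let $n=kr$ with $k,r\ge2$. There are smooth projective $n$-folds of
Picard number one whose ample generator $L$ has arbitrarily large degree
and satisfies
$$
\frac{\ep(L)}{(L^n)^{1/n}}\le
\Bigl(\frac{r^2\,(k!)^r}{n!}\Bigr)^{1/n}<1.
$$
\end{prop}

\begin{proof}
By the Godeaux--Serre construction \cite{Se}, there is a smooth complete
intersection $Z$ of dimension $k+1$ with a free action of a cyclic group
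$\langle\sigma\rangle$ of order $r$. Since $k+1\ge3$, the group
$H^2(Z,\Z)$ is generated by the hyperplane class $H$. In particular
$Z_0=Z/\langle\sigma\rangle$ has Picard number one.

Let $Y_0\subset Z_0$ be a very general member of a sufficiently ample
linear system. Then $Y_0$ has Picard number one. For $k\ge3$ this is the
Lefschetz theorem. For $k=2$ it is the Noether--Lefschetz theorem in the
form of \cite{Mo}, which applies once $h^{2,0}(Y_0)>h^{2,0}(Z_0)$. Let
$Y\subset Z$ be the preimage of $Y_0$. Its degree $e=H^k\cdot Y$ can be
made arbitrarily large. By the Lefschetz theorem, $Y$ is simply
connected and $H|_Y$ is primitive in $H^2(Y,\Z)$. Hence
$\NS(Y)^\sigma=\Z\,H|_Y$.

Consider the automorphism
$$
g(y_1,\dots,y_r)=(y_2,\dots,y_r,\sigma y_1)
$$
of $Y^r$. We have $g^r=(\sigma,\dots,\sigma)$, and $g$ has order $r^2$.
Every element of prime order in $\langle g\rangle$ is a power of $g^r$,
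so $\langle g\rangle$ acts freely and $X=Y^r/\langle g\rangle$ is
smooth. Since $Y$ is simply connected, $\NS(Y^r)=\NS(Y)^{\oplus r}$. Its
$g$-invariant part is generated by $H_1+\dots+H_r$, where $H_i$ comes
from the $i$-th factor. Thus $X$ has Picard number one, and its ample
generator $L$ pulls back to $a(H_1+\dots+H_r)$ for some integer $a\ge1$.
Consequently
$$
L^n=\frac{n!}{r^2\,(k!)^r}\,a^ne^r,
$$
which tends to infinity with $e$.

Every point of $X$ lies on the image $V$ of some
$Y\times\{(y_2,\dots,y_r)\}$, and $\deg V\le a^ke$. By
\cite[Proposition~5.1.9]{La2}, we have
$\ep(L)\le(\deg V)^{1/k}\le ae^{1/k}$, which gives the first inequality.
The second holds because
$n!/(k!)^r=\prod_{i=2}^r\binom{ik}{k}\ge6^{r-1}>r^2$.
\end{proof}

\begin{rmk}
For $n=4$ the bound in the proposition is $(2/3)^{1/4}$. For $k=2$ and
$n\to\infty$ it is $O(1/n)$. So Question~\ref{question} cannot be
repaired by asking only for a positive lower bound independent of the
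dimension.
\end{rmk}

We now come to the main theorem, in which the Picard number is
arbitrary. It says that a definite gap between $\ep(L)$ and $v$ is
always accompanied by a divisor class of degree $O(v^{n-1})$.

\begin{thm}\label{main}
For every $n\ge2$ there is an integer $N$ with the following property.
Let $X$ be a hyperk\"ahler manifold, a Calabi--Yau manifold or a simple
abelian variety, of dimension $n$. Let $L$ be an ample line bundle on
$X$, and suppose that $\ep(L)=(1-\theta)v$ with $\theta>0$. Then there
is a pseudoeffective class $D\in\Pic(X)$, not numerically trivial, such
that
$$
D\cdot L^{n-1}\le2\,(2n/\theta)^N\,v^{n-1}.
$$
In the first two cases one can take $N=n$.
\end{thm}

\begin{proof}
Suppose first that $X$ is hyperk\"ahler or Calabi--Yau. Fix $m\gg0$, and
put $h=h^0(X,mL)$. Let $\cF^j\subset H^0(X,mL)\otimes\cO_X$ be the
kernel of the evaluation map to the bundle of $(j-1)$-jets of $mL$.
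These sheaves form a finite decreasing filtration of the trivial bundle
$\cF^0$, and taking leading forms gives inclusions
$$
\cG_j:=(\cF^j/\cF^{j+1})\otimes\cO_X(-mL)\subset S^j\Omega_X.
$$
By semistability, $\mu(\cG_j)\le0$ whenever $\cG_j\ne0$. Since $\cF^0$
is trivial, we have
\begin{equation}\label{plucker}
\sum_{\cG_j\ne0}\rk\cG_j\cdot\mu(\cG_j)=-mh.
\end{equation}

Put $\tau=(1-\theta/2)v$ and $j_0=\lceil\tau m\rceil$. The rank of
$\cF^{j_0}$ is at least $h-\binom{j_0+n-1}{n}$. The ratio of this number
to $h$ tends to $1-(\tau/v)^n>\theta/2$ as $m\to\infty$. So we may
assume that
$$
\sum_{j\ge j_0}\rk\cG_j\ge\theta h/2.
$$
No term in \eqref{plucker} is positive, so there is an index $j\ge j_0$
with $\cG_j\ne0$ and $\mu(\cG_j)\ge-2m/\theta$. As
$j\ge\tau m\ge vm/2$, this gives
\begin{equation}\label{slope}
\mu(\cG_j)\ge-\frac{4}{\theta v}\,j.
\end{equation}

Let $x$ be very general. Since $\ep(L)<(1-\theta/2)\tau$, there is an
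integral curve $\Gamma$ through $x$ with
$$
\rho:=L\cdot\Gamma/\mult_x\Gamma\le(1-\theta/2)\tau.
$$
On the blow-up of $X$ at $x$, let $p\in P_x$ be a point where the strict
transform of $\Gamma$ meets the exceptional divisor. Every nonzero form
$f\in\cG_j(x)$ is the leading form of a section $s$ of $mL$ with
$\ord_xs=j$. By Lemma~\ref{diff}(ii),
$$
\mult_\Gamma s\ge j-m\rho\ge j\,(1-\rho/\tau)\ge\theta j/2.
$$
The strict transform of the divisor of $s$ thus has multiplicity at
least $\theta j/2$ along the strict transform of $\Gamma$, and in
particular at $p$. Its restriction to $P_x$ is defined by $f$, so
$\mult_pf\ge\theta j/2$.

In view of \eqref{slope}, we can apply Lemma~\ref{height} to $\cG_j$
with $\sigma=\theta/2$ and $\beta=4/(\theta v)$. We obtain a subvariety
$W\subsetneq P$ dominating $X$ such that
$$
D_W\cdot L^{n-1}\le
\frac{4n}{\theta v}\Bigl(\frac{2n}{\theta}\Bigr)^{n-1}v^n
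=2\Bigl(\frac{2n}{\theta}\Bigr)^nv^{n-1}.
$$
By Lemma~\ref{chow}, the class $D=D_W$ has the required properties.

Suppose now that $X$ is a simple abelian variety. By translation,
$\ep(L;x)=\ep(L)$ at every point. We first recall the proof of
Nakamaye's bound \cite{Na1}
\begin{equation}\label{nakamaye}
\ep(L)\ge v/n.
\end{equation}
Let $\Gamma$ be an integral curve through $0$, put
$\rho=L\cdot\Gamma/\mult_0\Gamma$, and let $\Gamma_i$ be the sum of $i$
copies of $\Gamma$. Since $X$ is simple, $\dim\Gamma_i=i$ for $i\le n$.
Let $s$ be a nonzero section of $mL$, of order $j$ at a very general
point $x$. Applying Lemma~\ref{diff}(ii) to the curves $y+\Gamma$, for
the very general points $y\in x+\Gamma_{i-1}$, we see by induction that
$s$ has multiplicity at least $j-im\rho$ along $x+\Gamma_i$. As
$\Gamma_n=X$, this forces $j\le nm\rho$. For every $t<v$ we can choose
$m$ and $s$ with $j\ge tm$, and \eqref{nakamaye} follows.

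For a subvariety $V$ of dimension $k$, write $\lambda(V)=\deg V/v^k$.
Proposition~\ref{small} gives a subvariety $V$ with $0<k<n$ and
$\lambda(V)\le(n/\theta)^{n-1}$. If $k\ge2$, then Lemma~\ref{polar} and
\eqref{nakamaye} give a subvariety $V'$ of dimension $k-1$ with
$$
\lambda(V')\le n\,(2n)^n\,\lambda(V)^2.
$$
After at most $n-2$ such steps we reach an integral curve $C$ with
$\lambda(C)\le(2n/\theta)^{N'}$, where $N'$ depends only on $n$.

Since $X$ is simple, the sum map $\Sigma:C^{n-1}\to X$ is generically
finite onto a divisor $D$. Let $L_i$ be the pull-back of $L$ from the
$i$-th factor. The class $(n-1)\sum L_i-\Sigma^*L$ is nef, being
numerically the sum of the pull-backs of $L$ by the pairwise
differences. Hence
$$
D\cdot L^{n-1}\le(\Sigma^*L)^{n-1}
\le(n-1)^{n-1}(n-1)!\;\lambda(C)^{n-1}\,v^{n-1}.
$$
As $2n/\theta\ge4$, the right side is at most $(2n/\theta)^Nv^{n-1}$ for
some $N$ depending only on $n$.
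\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-intro}]
An abelian variety of Picard number one is simple, so
Theorem~\ref{main} applies in all three cases. We may assume that
$\ep(L)=(1-\theta)v$ with $\theta>0$. The class $D$ is numerically a
positive integral multiple of $L$, so
$$
v^n\le D\cdot L^{n-1}\le2\,(2n/\theta)^Nv^{n-1}.
$$
Taking $N\ge2$, we get $\theta\le2^{1/N}\,2n\,v^{-1/N}\le3n\,d^{-1/(nN)}$.
This is the assertion, with $\kappa=1/(nN)$.
\end{proof}

\end{document}
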